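\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theo}{Theorem}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{example}[theo]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}
\title[Abstract and embedded equisingularity]{Abstract and embedded equisingularity of surfaces in $\CC^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We study holomorphic families $f_t:(\CC^3,O)\to(\CC,0)$ of reduced germs with arbitrary singularities. We ask how much must be known about the surfaces $X_t=f_t^{-1}(0)$ in order to trivialise the functions.

Fern\'andez de Bobadilla and Pe Pereira~\cite{BP} call a family \emph{equisingular at the normalisation} if its normalisation is topologically trivial, together with the preimages of the singular locus and of the origin. They prove that this is equivalent to topological $R$-equisingularity, provided that every generic transversal singularity has a smooth branch or that L\^e's conjecture holds.

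We show that no trivialisation has to be assumed. Call the family \emph{$\chi$-constant} if, in a small ball around any point of any fibre, the nearby fibres have Euler characteristic $1$ (Definition~\ref{chi}). Our main result is the following.\\

\noindent\textbf{Theorem A.} {\it Suppose that every $f_t$ is singular at $O$. Locally over a smooth base of any dimension, the following conditions are equivalent:
\begin{enumerate}[(i)]
\item the family is topologically $R$-equisingular;
\item it is equisingular at the normalisation;
\item it is abstractly topologically equisingular;
\item it is $\chi$-constant, and the germs $(X_t,O)$ are homeomorphic to each other.
\end{enumerate}}
\vspace{.2cm}

Thus the weakest and the strongest of the topological notions in~\cite{BP} coincide. Conditions (iii) and (iv) say nothing about the embedding. Nor are their homeomorphisms required to preserve the singular locus, which they need not see: a cuspidal edge is a topological manifold. The main step of the proof is a $\mu$-constant theorem for non-normal surfaces.\\

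\noindent\textbf{Theorem B.} {\it A family over a disc is $\chi$-constant if and only if the pair formed by its normalisation and the preimage of its singular locus is topologically trivial.}\\

For the simplest transversal type, the Euler characteristic alone decides.\\

\noindent\textbf{Theorem C.} {\it Let $f_t$ be a family over a disc, and suppose that all generic transversal singularities of $f_0$ are of Morse type. Then $f_t$ is $\chi$-constant if and only if $f_t(z+x(t))$ is topologically $R$-equisingular for some holomorphic $x(t)$ with $x(0)=O$.}\\

For isolated singularities, $\chi$-constant means $\mu$-constant. Theorem~C is then the case left open by L\^e and Ramanujam~\cite{LR}, which was recently settled in~\cite{OAI}. The idea of comparing an Euler characteristic with Langer's inequality on a log minimal model is due to~\cite{OAI}. That proof continues through Okuma's simultaneous resolution theorem for normal Gorenstein surfaces. Here the normalisation need not be Gorenstein and it carries a boundary, so we analyse its log canonical model directly.

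To pass from Theorem~B to Theorem~A we use the unconditional trivialisation theorem of~\cite{BP}, and also L\^e's conjecture. The latter was proved in~\cite{Bo} for surfaces containing a smooth curve. Portilla Cuadrado~\cite{Po} has reduced it to parametrisations of order at most $4$, and has announced a proof of the remaining cases. We include a full proof in Section~\ref{sing}, without any claim of priority.

Section~\ref{ex} shows that neither half of (iv) can be omitted, that Theorem~C fails for transversal triple points, and that (iii) does not imply (i) in $\CC^4$. We do not decide whether constancy of the embedded topological type alone implies (i).

\section{Setting}

Let $T$ be a ball around $0$ in $\CC^k$. Let $f$ be holomorphic near $T\times\{O\}\subset T\times\CC^3$ and vanish on it, with every $f_t$ reduced. All statements are local, so $T$ may be shrunk. Put $X=f^{-1}(0)$, and let $\Sigma$ be the union of the singular loci $\Sigma_t$ of the $X_t$. Let $n:\hat X\to X$ be the normalisation, $\hat\Sigma=n^{-1}(\Sigma)$ and $\hat T=n^{-1}(T\times\{O\})$. Projections to $T$ are denoted by $\tau$, and fibres by a subscript.

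\begin{definition}[\cite{BP}]
The family is \emph{topologically $R$-equisingular} if $f(\Phi(t,z))=f_0(z)$ for a homeomorphism germ $\Phi$ of $T\times(\CC^3,O)$ over $T$. It is \emph{equisingular at the normalisation} if $(\hat X,\hat\Sigma,\hat T)$ is topologically trivial over $T$. It is \emph{abstractly topologically equisingular} if $(X,T\times\{O\})$ is topologically trivial over $T$.
\end{definition}

\begin{definition}\label{chi}
A family over a disc is \emph{$\chi$-constant} if the Milnor fibre of $\tau|_X$ at every point of $X$ has Euler characteristic $1$. A general family is $\chi$-constant if its pull-back to every holomorphic arc in $T$ is $\chi$-constant.
\end{definition}

This is a condition on the nearby cycles of the constant sheaf. Hence abstractly topologically equisingular families are $\chi$-constant.

\begin{definition}
A point of a surface in $\CC^3$ is \emph{ordinary} if it is smooth, or if the singular locus is a smooth curve there and the transversal slices form a $\mu$-constant family of plane curves. The other points, which are isolated, are \emph{special}.
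\end{definition}

\noindent\textbf{Notation.} We fix a closed Milnor ball $B$ for $X_0$ with no special point other than $O$, and consider all spaces over $T\times B$.\\

We shall use three theorems. The first is~\cite[Theorems A and B]{BP}.

\begin{theo}\label{BP}
Topological $R$-equisingularity implies equisingularity at the normalisation. The converse holds if L\^e's conjecture is true. It also holds if $(\Sigma,T\times\{O\})$ is topologically trivial and the transversal Milnor number is locally constant on $\Sigma\setminus(T\times\{O\})$.
\end{theo}

\begin{theo}[{\cite[Theorem 1.8]{Fu}}]\label{dlt}
Let $(V,o)$ be a normal analytic germ and $A$ an effective integral divisor with $K_V+A\sim0$. There is a projective bimeromorphic morphism $Z\to V$, with $Z$ $\mathbb Q$-factorial over $o$, with the following properties. If $A_Z$ is the reduced sum of the strict transform of $A$ and all exceptional divisors, then $(Z,A_Z)$ is dlt. Moreover $K_Z+A_Z\sim-G$ is semiample over $V$, where $G\geq0$ is supported on $A_Z$ and has push-forward $A-A_{\rm red}$.
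\end{theo}

The model $Z$ comes from running the minimal model program on a log resolution. We therefore take $Z\to V$ to be an isomorphism over the simple normal crossing locus of $(V,A_{\rm red})$.

\begin{theo}[{\cite[Theorem 0.1]{La}}]\label{BMY}
Let $(S,A)$ be a projective log canonical surface pair with $A$ reduced and $K_S+A$ semiample. Then $(K_S+A)^2\leq3e_{\rm orb}(S,A)\leq3\chi(S\setminus A)$.
\end{theo}

We also use adjunction and finite covers of pairs as in~\cite[Chapters 4 and 5]{KM}. In particular, let $(S,A)$ be a log canonical surface pair with $A$ reduced. At a point of $A$, the surface has a quotient singularity, and $A$ is smooth or nodal. If $A$ is smooth and $K_S+A$ is Cartier there, then $S$ is smooth there. The argument for the next lemma goes back to Elkik~\cite{El}.

\begin{lema}\label{normal}
Let $(W,w)$ be a normal threefold germ. Let $H$ be a Cartier divisor through $w$, smooth outside $w$, whose normalisation $H^\nu$ has rational singularities. Then $W$ is Cohen--Macaulay and $H$ is normal.
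\end{lema}
\begin{proof}
Let $\rho:\tilde W\to W$ be a resolution on which the strict transform $\tilde H$ is smooth. By Grauert--Riemenschneider vanishing, $\rho_*\omega_{\tilde W}(\tilde H)\subset\omega_W(H)$ surjects onto $\rho_*\omega_{\tilde H}=\omega_{H^\nu}=\omega_H$. So the injection $\omega_W(H)/\omega_W\to\omega_H$ is an isomorphism, and $\omega_W$ has depth $3$. Its dual $\calO_W=\mathcal{H}om(\omega_W,\omega_W)$ is then Cohen--Macaulay, and Serre's criterion applies to $H$.
\end{proof}

\section{Families with constant Euler characteristic}

\begin{lema}\label{transv}
Let $f_t$ be $\chi$-constant and let $x\in\Sigma_{t_0}$ be ordinary. Near $(t_0,x)$, the space $X$ is a $\mu$-constant family of plane curves along the manifold $\Sigma$.
\end{lema}
\begin{proof}
Let $\Sigma_{t_0}$ be the $z_3$-axis. The Euler characteristic of the curve $\{f_t=0,\ z_3=s\}$ is $1$ minus the sum of the Milnor numbers of the critical points of $f_t|_{z_3=s}$ with nonzero value. Restrict $t$ to a line through $t_0$. For general $s$, nearby cycles commute with slicing by $z_3=s$, so this Euler characteristic is $1$ for $t$ near $t_0$. Hence the symmetric functions of the critical values, which are holomorphic in $(t,s)$, vanish identically. By the non-splitting theorem~\cite{Le}, each slice has a single critical point. These points form a holomorphic section, along which $f$ and $df$ vanish.
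\end{proof}

Such a family has a simultaneous parametrisation and satisfies Thom's condition. In particular $\hat X$ and $\hat\Sigma$ are smooth over $T$ there, and $\hat\Sigma\to\Sigma$ is a covering. The proof used the hypothesis only at general points of $\Sigma_{t_0}$.

Until the end of Section~\ref{norm}, apart from Lemma~\ref{collar}, the base $T$ is a disc and $f_0$ is singular at $O$.

\begin{lema}\label{euler}
Suppose that the conclusion of Lemma~\ref{transv} holds along $\Sigma_0\setminus\{O\}$. Then $\chi(X_t)\geq1$. If equality holds, then $f_t$ has no critical point outside $X_t$, and
\[\chi(X_t\setminus\Sigma_t)=0,\qquad\chi(\Sigma_t)=1.\]
\end{lema}
\begin{proof}
By Thom's condition, $f_t^{-1}(c)$ is transverse to $\partial B$ for $0<|c|\leq\delta$ and small $t$. The tube $|f_t|\leq\delta$ is contractible, as it is for $t=0$. Computing its Euler characteristic fibre by fibre gives $\chi(X_t)=1+\sum\mu(f_t,x)$, summed over the critical points $x\notin X_t$.

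If there are none, then $f_t$ defines over the punctured disc a fibration isomorphic to the Milnor fibration of $f_0$. We now argue as in~\cite{Le}. The Lefschetz number of the monodromy is the Euler integral over $X_t$ of the local Lefschetz numbers. These are $1$ at smooth points and $0$ at singular points~\cite{AC}. The same theorem applied to $f_0$ gives $\chi(X_t\setminus\Sigma_t)=0$.
\end{proof}

\begin{lema}\label{noisol}
Let $f_t$ be $\chi$-constant. If $\Sigma_0$ is a point, so is $\Sigma_t$, with the same Milnor number. If $\Sigma_0$ is a curve, then $\Sigma_t$ has no isolated points.
\end{lema}
\begin{proof}
The first assertion follows from Lemma~\ref{euler}. For the second, take generic linear coordinates $(l,z')$ and a box $P=\{|l|\leq r,\ |z'|\leq R\}\subset B$ with $r\ll R$. Put $g=f_t+\epsilon l^N$, where $N$ exceeds the polar ratios of $(f_0,l)$. For $t=0$ and small $\epsilon\neq0$, the only critical point of $g$ in $P$ is $O$.

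Let $(t,\epsilon)$ be small, with $\epsilon\neq0$. By Lemma~\ref{transv}, for $r/2\leq|s|\leq r$ the critical points of $f_t|_{l=s}$ with small value lie in $\Sigma_t$. Hence the critical points of $g$ lie in $|l|<r/2$, away from $\partial P$, and the fibres of $g$ over $|c|<|\epsilon|r^N$ are transverse to the faces of $P$. For fixed $t$, a critical value $c(\epsilon)$ satisfies $dc/d\epsilon=l^N$. It tends to $0$ with $\epsilon$ by Lemma~\ref{euler}, so $|c(\epsilon)|\leq|\epsilon|(r/2)^N$.

Distinguished systems of vanishing cycles can therefore be transported over the connected set of these parameters. Their Dynkin diagrams are those of the isolated singularity $f_0+\epsilon l^N$. They are connected by the theorem of Gabrielov and Lazzeri~\cite[Vol.~II, \S3]{AGV}.

Suppose that $x$ is isolated in $\Sigma_t$, and take a Milnor ball $B_x$ for $f_t$ at $x$. For very small $\epsilon$, all the above fibres are transverse to $\partial B_x$. Each vanishing cycle then lies inside or outside $B_x$, according to the position of its critical point. There are critical points inside $B_x$. There are also critical points outside, where the curves of $\Sigma_t$ meet $l=0$. This disconnects the diagram, a contradiction.
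\end{proof}

\section{Equisingularity at the normalisation}\label{norm}

\subsection{A triviality criterion}
The following lemma will remove finite base changes, and will allow bases of any dimension. It is a version of the engulfing argument in~\cite[Essay II]{KS}.

\begin{lema}\label{collar}
Let $M$ be a smooth manifold with boundary and $N$ a closed neat submanifold. Let $\tau$ map $M$ to a ball in $\mathbb R^d$, submersively on $M,N,\partial M,\partial N$ and properly on $\partial M$. Suppose that every fibre $(M_t,N_t)$ is diffeomorphic to $(\partial M_t,\partial N_t)\times[0,\infty)$. Then $(M,N)$ is smoothly trivial over any smaller closed ball.
\end{lema}
\begin{proof}
We work over that closed ball; all maps and vector fields preserve $N$ and the fibres. Let $c:\partial M\times[0,1]\to M$ be a collar, let $a<1$, and let $K$ be compact. It is enough to find a diffeomorphism $\Phi$ which fixes $c(\partial M\times[0,a])$ and stretches $c(\partial M\times[0,1))$ over $K$. Iterating along an exhaustion then gives $M\cong\partial M\times[0,1)$, and Ehresmann's theorem trivialises the boundary.

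Choose $a=a_0<\dots<a_{d+1}<1$. Put $C_i=c(\partial M\times[0,a_i])$ and $K_0=K$. Suppose that $K_i$ is defined. By uniqueness of collars, each fibre has a compactly supported vector field, zero near $C_i$, whose time-one flow stretches the interior of $C_{i+1}$ over $K_i$. An extension of this field has the same properties on nearby fibres. Finitely many such fields serve all fibres. Let $K_{i+1}$ be a compact set containing $K_i$ and their supports.

For $i=0,\dots,d$ this gives $d+1$ open covers of the base. They have a common refinement consisting of $d+1$ families of disjoint open sets. Over each set of the $i$-th family use a field of the $i$-th stage, multiplied by a cut-off function. Choose these functions so that the sets where they equal $1$ cover the base.

Let $\varphi_i$ be the resulting time-one flow and put $\Phi=\varphi_0\circ\dots\circ\varphi_d$. Consider a fibre where an $i$-th cut-off equals $1$. There the $\varphi_j$ with $j>i$ fix $C_{i+1}$, the map $\varphi_i$ stretches it over $K_i$, and the $\varphi_j$ with $j<i$ preserve $K_i$. So $\Phi$ is as required.
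\end{proof}

\subsection{The normalisation of a $\chi$-constant family}
Let $V$ be a connected component of $\hat X$, and $o$ its point over $(0,O)$. By Grothendieck's connectedness theorem, $V_0\setminus\{o\}$ is connected.

\begin{prop}\label{structure}
Let $f_t$ be $\chi$-constant. After a base change $t\mapsto t^m$, each $V$ has a holomorphic section $\sigma$ such that $(V,\hat\Sigma\cap V,\sigma)$ is topologically trivial over $T$. Outside $\sigma$, the trivialisation is a diffeomorphism of smooth pairs.
\end{prop}

\begin{proof}
Suppose first that $X_0$ has an isolated log canonical singularity. It is then simple, simple elliptic or a cusp. Its $\mu$-constant deformations are induced from Arnold's normal forms~\cite{AGV}, which are Whitney equisingular, and the result follows. We set this case aside. If $X_0$ has any other isolated singularity, then the singular point of $X_t$ is not a rational double point. Indeed the Milnor lattice is constant~\cite{LR}, and it is definite only for rational double points~\cite{Du}.

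Let $C$ be the conductor divisor of $V$, so that $K_V+C\sim0$. Put $D=C_{\rm red}$ and $U=V\setminus\hat\Sigma$. By Lemma~\ref{noisol}, either $\hat\Sigma\cap V=D\neq0$, or we are in the isolated case and $D=0$. By Lemma~\ref{transv}, the pair $(V,D)$ is smooth over $T$ near $V_0\setminus\{o\}$. We shall prove that $\chi(U_t)\geq0$ for $t\neq0$, and study the case of equality.\\

\noindent\textbf{Step 1.} We express $\chi(U_t)$ on a dlt model. Apply Theorem~\ref{dlt} to $A=C+V_0$, and let $\Delta$ be the horizontal part of $A_Z$. For small $t\neq0$ we have $Z_t\setminus\Delta_t=U_t$. In the isolated case this holds because the singular point of $V_t$ is not log terminal.

For $y\in Z_0$, let $e(y)$ be the Euler characteristic of $U_t$ in a small ball around $y$, for $0<|t|\ll1$. Nearby cycles commute with proper push-forward. So, if $F$ is the fibre of $Z\to V$ over $o$,
\begin{equation}\label{integral}
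\chi(U_t)=\int_Fe\,d\chi.
\end{equation}

We claim that $e(y)=0$ if $y$ lies on at least two components of $A_Z$. If it lies on three, the dlt pair has normal crossings at $y$. If it lies on exactly two, take a finite cover, \'etale in codimension one, on which their preimages $A_1,A_2$ are Cartier. Then $A_1$ is normal and $(A_1,A_2|_{A_1})$ is plt. So the Cartier divisor $A_2|_{A_1}$ is a smooth curve. Hence the cover is smooth and $A_1+A_2$ has normal crossings.

In both cases $\tau$ is a monomial in the boundary coordinates, so its nearby fibre minus the boundary has Euler characteristic $0$. The cover is \'etale over the smooth surface $U_t$, and the claim follows.

Now make a base change whose degree is divisible by the multiplicities of $Z_0$, and normalise $V$ and $Z$. The fibre $Z_0$ becomes reduced. The divisor $L=K_Z+\Delta+Z_0\sim-G$ is the pull-back of the former $K_Z+A_Z$. The pair is log canonical, its boundary components are normal, and it is plt at points lying on only one of them. The nearby fibre at an old point splits into isomorphic pieces, so the claim still holds.

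Let $Z\to Y\to V$ be the factorisation defined by the semiample divisor $L$. We keep the names $\Delta$ and $G$ on $Y$. The pair $(Y,\Delta+Y_0)$ is log canonical, and $-G$ is ample over $V$.\\

\noindent\textbf{Step 2.} We show that $\chi(U_t)>0$ if $Y_0$ has a compact component. Let $S_1,\dots,S_r$ be the compact components of $Z_0$. By assumption some $L^2\cdot S_i$ is positive, so $G$ meets $F$. As $G$ is effective and $-G$ is nef, $F\subset\Supp G$.

The strict transform of $V_0$ is not a component of $G$. So each point of $F$ which lies on only one boundary component lies in some $S_i\setminus A_i$, where $A_i$ is the intersection of $S_i$ with the other boundary components. At such a point $U_t$ is a smoothing of a quotient singularity. Its Milnor fibre has $b_1=0$, so $e\geq1$.

Outside $A_i$ the normal divisor $S_i$ is Cartier. Hence adjunction gives $L|_{S_i}=K_{S_i}+A_i$ with $A_i$ reduced. By \eqref{integral} and Theorem~\ref{BMY},
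\[\chi(U_t)\geq\sum_i\chi(S_i\setminus A_i)\geq\frac13\sum_iL^2\cdot S_i>0.\]

\noindent\textbf{Step 3.} Suppose that $Y_0$ has no compact component. We show that $\chi(U_t)\geq0$, and that equality makes $(Y,\Delta)$ locally analytically trivial over $T$.

Now let $F$ denote the fibre of $Y\to V$ over $o$. If $F$ is a curve, then $F\subset\Supp G\subset\Delta$. If $F$ is a point, then $Y=V$, and $D\neq0$ because the isolated log canonical case was set aside. In both cases $F\subset\Delta$ and $Y_t\setminus\Delta_t=U_t$, so \eqref{integral} holds on $Y$.

At a general point of $\Delta\cap Y_0$, log canonicity makes the boundary nodal. Thus the Cartier divisor $Y_0$ is smooth there, and $\Delta+Y_0$ has normal crossings. At these points $e=0$ and the pair is trivial.

Let $y$ be one of the finitely many other points of $F$. Let $(W,w)\to(Y,y)$ be the index-one cover of $K_Y+\Delta$, of degree $r$, and let $\Theta$ be the preimage of $\Delta$. The surface $W_0$ is smooth outside $w$, and unibranch by the connectedness theorem. Its normalisation is log canonical with nonzero boundary, so it has a quotient singularity. By Lemma~\ref{normal}, $W$ is Cohen--Macaulay and $W_0$ is normal.

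Since $\calO_W(-\Theta)\cong\omega_W$, the surface $\Theta$ is Cohen--Macaulay too. It is therefore a flat deformation of the smooth or nodal curve $\Theta_0$, and $\Theta_t$ is connected. The nearby fibre $W_t$ is a Stein surface with quotient singularities, whose boundary is a rational homology sphere. By duality it is connected and $b_1(W_t)=0$. Consequently
\[r\,e(y)=\chi(W_t)-\chi(\Theta_t)=b_2(W_t)+b_1(\Theta_t)\geq0.\]
This proves that $\chi(U_t)\geq0$.

Suppose that $e(y)=0$. If $\Theta_0$ is smooth, so is $W_0$, and $(W,\Theta)$ is smooth over $T$. If $\Theta_0$ is nodal, the node is not smoothed, since $b_1(\Theta_t)=0$. Then $\Theta$ has two components $\Theta^1$ and $\Theta^2$, and we claim that $\Theta^1$ is $\mathbb Q$-Cartier.

A multiple of $\Theta^1$ is Cartier on $W\setminus\{w\}$, where the singularities are transversally quotient. The link of $W$ is the union of a neighbourhood of the link of $W_0$ and a mapping torus of the rationally acyclic space $W_t$. By Mayer--Vietoris, $H^2(W\setminus\{w\},\ZZ)$ is finite. Also $H^1(W\setminus\{w\},\calO)=0$, because $W$ has depth $3$. The exponential sequence proves the claim.

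Pass to the index-one cover of $\Theta^1$. Its special fibre is normal by Lemma~\ref{normal}. The boundary of that fibre is nodal, and one of its two branches is Cartier. So the fibre is smooth.

In every case, $(Y,\Delta)$ has near $y$ a finite cover, \'etale in codimension one, which is a relative normal crossing pair over $T$. On the cover, $\partial/\partial t$ lifts to a holomorphic vector field tangent to the boundary. Its trace, divided by the degree, is such a field on $Y$, and the flow trivialises $(Y,\Delta)$ near $y$.\\

\noindent\textbf{Step 4.} By Lemma~\ref{euler}, the numbers $\chi(U_t)$ of the components $V$ add up to $0$. So all of them vanish, and every $(Y,\Delta)$ is locally analytically trivial. Patch the local fields by a partition of unity, tangentially to the preimage of $\partial B$. This gives a trivialisation of $(Y,\Delta)$ which is smooth on the smooth locus and preserves the components of $\Delta$.

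If $Y=V$, let $\sigma$ be the trajectory of $o$ under a holomorphic field. Otherwise $F$ is the union of the compact curves of $\Delta_0$. It is carried onto the union of the compact curves of $\Delta_t$, which is the exceptional locus of $Y_t\to V_t$. This locus is thus connected, and it contracts to a point $\sigma(t)$. The trivialisation descends to $V$.
\end{proof}

\noindent\textbf{Notation.} Call $V$ \emph{plain} if the normalisation of $V_0$ is smooth and the preimage of $\Sigma_0$ in it is a smooth curve. Then $(V,D)$ is smooth over $T$, by Lemma~\ref{normal}. If $V$ is not plain, $\sigma(t)$ is the only point where $(V_t,\hat\Sigma_t)$ is not a smooth surface with a smooth or empty curve. In that case the section, which we denote by $\sigma_V$, exists without base change.

\subsection{Proof of Theorem B}
The theorem is clear if $f_0$ is smooth. Let $f_t$ be $\chi$-constant. Plain components are analytically trivial. For any other component, Proposition~\ref{structure} shows that Lemma~\ref{collar} applies to $V\setminus\sigma_V$ over the original disc. The trivialisation extends to $V$, which is the fibrewise one-point compactification.

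Conversely, let $(\hat X,\hat\Sigma)$ be trivial, and work in a small ball around a point $x\in\Sigma_0$. Near each point of $n^{-1}(x)$, the nearby fibres of $\hat X$ and $\hat\Sigma$ are acyclic. So $\chi(X_t\setminus\Sigma_t)=0$, that is, $\chi(X_t)=\chi(\Sigma_t)$. Moreover $X_t$ is connected, and the images of these acyclic pieces meet only in $\Sigma_t$. Hence $\Sigma_t$ is connected and $\chi(X_t)\leq1$.

If $x$ is a general point of a curve in $\Sigma_0$, then $\Sigma_t$ has the homotopy type of a finite set, so $\chi(X_t)=1$. Thus the conclusion of Lemma~\ref{transv} holds along $\Sigma_0\setminus\{O\}$, and Lemma~\ref{euler} gives $\chi(X_t)=1$ at $O$. Over a small punctured disc the family is locally trivial, so there is nothing more to check.\qed

\section{Equisingularity at the singular locus}\label{sing}

This section concerns a single surface. Its first result is L\^e's conjecture.

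\begin{theo}\label{Le}
The image of an injective holomorphic germ $n:(\CC^2,0)\to(\CC^3,O)$ is ordinary at $O$.
\end{theo}

\begin{proof}
The map $n$ is the normalisation of its image $\{f=0\}$. So the image is smooth unless its singular locus $\Sigma$ is a curve, which we now assume. In generic linear coordinates, $\pi=(n_1,n_2)$ is finite and we may take $f(z)=\prod_{\pi(q)=(z_1,z_2)}(z_3-n_3(q))$.\\

\noindent\textbf{Step 1.} We establish a trace formula. For $h\in\calO_{\CC^2,0}$ put
\[\eta_h(p)=\sum_{\pi(q)=\pi(p),\ q\neq p}\bigl(h(q)-h(p)\bigr)\,d\log\bigl(n_3(p)-n_3(q)\bigr).\]
This is the trace of a form on the normalisation of the non-diagonal components of $\{\pi(p)=\pi(q)\}$. By injectivity, the logarithmic poles lie in $\{p=q\}$, where they are cancelled by $h(q)-h(p)$. So $\eta_h$ is holomorphic outside $0$, and hence at $0$.

Let $\Gamma$ be a branch of $n^{-1}(\Sigma)$, with transversal multiplicity $e\geq2$. At a general point of $\Gamma$ there are coordinates $(U,Y)$ with $\Gamma=\{Y=0\}$ and
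\[n=\Bigl(U,\ \varphi(U)+Y^e,\ c_0(U)+\sum_{j\geq e}c_j(U)Y^j\Bigr).\]
For an $e$-th root of unity $\zeta\neq1$, let $m_\zeta$ be the least $j$ with $c_j\neq0$ and $\zeta^j\neq1$. Put
\[\beta=\max m_\zeta,\qquad c=c_\beta,\qquad N=\beta+\sum m_\zeta.\]
Let $\Lambda(U)$ be the leading coefficient in $Y$ of $(\partial f/\partial z_3)\circ n$, and write $a=\partial_Yh(U,0)$. We claim that along $\Gamma$
\begin{equation}\label{trace}
d\eta_h=\Bigl(-Na'+a\,\frac{(\Lambda c)'}{\Lambda c}\Bigr)\,dU\wedge dY.
\end{equation}

The sheet $q=(U,\zeta Y)$ contributes $(\zeta-1)(m_\zeta a'-a\,c'_{m_\zeta}/c_{m_\zeta})\,dU\wedge dY$. The remaining sheets add $n^*\theta-h\,n^*d\log f_1$ to $\eta_h$. Here $\theta$ is a holomorphic form near the image point in $\CC^3$, and the unit $f_1$ is the factor of $f$ given by those sheets. Since $\partial_Yn=0$ on $\Gamma$, they contribute $a(\log f_1)'\,dU\wedge dY$.

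Each set $\{1\}\cup\{\zeta:m_\zeta\geq j\}$ is a group. So the sum of the $\zeta$ with $m_\zeta=j$ is $0$ for $j<\beta$, and is $-1$ for $j=\beta$. As $\Lambda$ is a constant multiple of $f_1\prod c_{m_\zeta}$, formula \eqref{trace} follows.\\

\noindent\textbf{Step 2.} We show that $n^{-1}(\Sigma)$ is smooth. Take coordinates $(u,y)$ at $0$, put $\Omega=du\wedge dy$, and write $d\eta_h=b_h\Omega$. For $h,k\in\{u,y\}$, the functions $b_{hk}-hb_k-kb_h$ are the components of a holomorphic symmetric tensor. By \eqref{trace}, its restriction to $\Gamma$ is
\[-N\,\frac{\partial_U\otimes\partial_Y+\partial_Y\otimes\partial_U}{\Omega(\partial_U,\partial_Y)}.\]

Contracting with $\Omega$ gives a holomorphic endomorphism of the tangent bundle. Along $\Gamma$ it has eigenvalues $N$ and $-N$, with eigenvectors $\partial_U$ and $\partial_Y$. By continuity at $0$, the number $N>0$ is the same for all branches. The eigenvalue close to $N$ is simple near $0$, so its eigenlines define a nonsingular foliation. Every branch is tangent to this foliation, and therefore equals the leaf through $0$.

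We may now assume that $n^{-1}(\Sigma)=\Gamma=\{y=0\}$. Take $h=y$ in \eqref{trace}, so that $a=\partial_Yy$. We obtain
\begin{equation}\label{unit}
d\log(\Lambda c/a^N)=b_y\,du\quad\text{on }\Gamma\setminus\{0\},
\end{equation}
and the right-hand side is holomorphic at $0$.\\

\noindent\textbf{Step 3.} We blow up a pencil. The conductor is generated by $y^{\sum m_\zeta-e+1}$, so $y^N=g\circ n$ for some $g\in\calO_{\CC^3,O}$. Let $W$ be the normalised blow-up of the ideal $(f,g)$, whose zero set is $\Sigma$. Put $s=g/f:W\to\PP^1$.

Consider first a general slice $z_1=U$. Let $E$ be the last divisor in the minimal embedded resolution of the branch $f=0$, and contract all the others. We use the description of this resolution by Puiseux series~\cite{Wa}. Let $\nu$ be the order of the group $\{1\}\cup\{\zeta:m_\zeta=\beta\}$. For $\lambda\neq-c$, the arc
\[Y\mapsto n(U,Y)+(0,0,\lambda Y^\beta)\]
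crosses $E$ transversely at the point with coordinate $w=(1+\lambda/c)^\nu$. The contracted surface is singular exactly at $w=0$ and $w=\infty$. At $w=0$ it is a cyclic quotient of some order $r>1$, and $E$ is the image of an axis. The function $z_2-\varphi(z_1)$ has order $e$ along $E$, and its strict transform avoids $w=0$.

On the above arc, the product formula for $f$ gives $f=\nu^{-1}\Lambda c\,(w-1)Y^N+\cdots$. Thus $f$ has order $N$ along $E$, and $E^2=-1/N$. Let $v$ be the order of $g$ along $E$. The strict transforms satisfy $\tilde g\cdot E=v/N$ and $\tilde f\cdot\tilde g=N-v$. If $\tilde g$ passed through the smooth point $w=1$, we would have $v\geq N$ and $N-v>0$. So $\tilde f$ and $\tilde g$ are disjoint, and $v=N$. The contracted surface is therefore the slice of $W$, and $s|_E$ has degree one:
\begin{equation}\label{mobius}
s|_E=s_2+\frac{\nu a^N}{\Lambda c}\cdot\frac1{w-1},
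\end{equation}
where $s_2$ depends only on the slice.

It follows that $W$ has a single exceptional divisor, again called $E$, with bijective normalisation $\Gamma\times\PP^1$. The Cartier divisor $\{s=\infty\}$ has normalisation $\CC^2$ and is smooth outside the point $(0,\infty)$ of $E$. By Lemma~\ref{normal} it is smooth, so $W$ is smooth at that point. So is $E$, which cuts out the reduced curve $y=0$ on this divisor.

The singular curves $w=0$ and $w=\infty$ therefore avoid $(0,\infty)$. They are the graphs of holomorphic functions $s_1(u)$ and $s_2(u)$. By \eqref{mobius} and \eqref{unit}, the logarithmic derivative of $s_1-s_2$ is holomorphic at $0$. Hence $s_1(0)\neq s_2(0)$.\\

\noindent\textbf{Step 4.} We prove that $\Sigma$ is smooth, by induction on $e$. Both $W$ and $E$ are smooth at all but finitely many points over $O$. So near the point $x=(0,s_1(0))$ they are smooth outside the curve $R=\{s=s_1(u)\}\subset E$.

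Let $(\tilde W,\tilde x)$ be the index-one cover of $E$ at $x$, and $\tilde E$ the preimage of $E$. The description of the slices shows that $\tilde E$ is smooth outside $\tilde x$. Its normalisation is a cover of a smooth surface branched only along the smooth curve $R$, so it is smooth. By Lemma~\ref{normal}, $\tilde E$ and $\tilde W$ are smooth. The covering group is cyclic of order $r$. We can choose coordinates $(\tilde u,\tilde w,\tilde y)$, with $\tilde E=\{\tilde y=0\}$, such that it fixes $\tilde u$ and acts on each of $\tilde w,\tilde y$ by a faithful character.

The quotient of $\{\tilde w=0\}$ is a smooth surface, with coordinates $(\tilde u,\tilde y^r)$, which meets $E$ exactly along $R$. Its projection $n'$ to $\CC^3$ is injective, is an immersion outside $R$, and maps $R$ onto $\Sigma$. The function $z_2-\varphi(z_1)$ shows that its transversal multiplicity is at most $e/r<e$. If this multiplicity is $1$, the image of $n'$ is normal, so $n'$ is an embedding and $\Sigma\cong R$ is smooth. Otherwise the induction hypothesis applies.

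Finally, the bijection $\Gamma\to\Sigma$ of smooth curves is an isomorphism, so we may take $n_1=u$. The slices form a family of injectively parametrised discs, each with one singular point. Their $\delta$-invariant is constant, and so is $\mu=2\delta$ (compare~\cite{Bo}).
\end{proof}

\begin{lema}\label{sheets}
Let $(S,x)\subset\CC^3$ be a surface germ whose components are injective images of $(\CC^2,0)$. Suppose that any two of them meet exactly along one and the same curve $C$, whose preimage in each $\CC^2$ is smooth. Then $x$ is ordinary.
\end{lema}
\begin{proof}
Each component $S^j=\{f_j=0\}$ is ordinary by Theorem~\ref{Le}, so we assume that there are at least two. We claim that $C$ is the singular locus of every singular component.

Suppose that this fails for $S^1$. On its normalisation we have $f_2=\psi^k$, where $\psi$ is a coordinate. At general singular points of $S^1$, which are unibranch, $f_2$ is a unit, so its root $\psi$ lies in $\calO_{S^1}$. As $S^1$ has depth $2$, the function $\psi$ extends to $(\CC^3,x)$. It restricts to a coordinate on the singular locus of $S^1$. Hence $C$ is a singular transversal slice, with ideal $(\psi,f_1)$, and $f_2=\psi^k+Af_1$ for some $A$.

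It follows that $S^2$ is singular, that $k\geq2$, and that $C$ is not the singular locus of $S^2$. By symmetry, $f_2$ is also a minimal generator of the ideal of $C$. So $A$ is a unit, which we absorb in $f_1$. On a slice $\psi=s\neq0$, the functions $f_2$ and $f_1$ have the same unique critical point, and there $f_2=s^k\neq0$. The singular locus of $S^2$ therefore lies in $\{\psi=f_2=0\}=C$. This contradiction proves the claim.

Thus $C$ is smooth, and every transversal branch has constant Milnor number. The branches meet only on $C$, so their intersection numbers are constant too.
\end{proof}

\section{Topological equisingularity}

\subsection{Reduction to arcs}
Consider the following properties of a fibre $X_t$ in $B$:
\begin{enumerate}[(a)]
\item it has no special point other than $O$;
\item removing the preimage of $O$ from its normalisation, and from the preimage of $\Sigma_t$, leaves a pair diffeomorphic to its boundary times $[0,\infty)$.
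\end{enumerate}

\begin{prop}\label{arcs}
Let $f_t$ be $\chi$-constant and singular at $O$, over a base of any dimension. Suppose that {\rm(a)} and {\rm(b)} hold near $0$ on every holomorphic arc through $0$. Then $f_t$ is topologically $R$-equisingular.
\end{prop}
\begin{proof}
The special points of the fibres form a constructible set. By curve selection, (a) holds for all small $t$. By Lemma~\ref{transv}, the pair $(M,N)=(\hat X\setminus\hat T,\hat\Sigma\setminus\hat T)$ is then smooth over $T$. Moreover the transversal Milnor number is locally constant on $\Sigma^*=\Sigma\setminus(T\times\{O\})$.

Stratify $T$ so that over each stratum the Whitney conditions hold along the origin. Along a stratum there is a locally uniform Milnor radius. By Ehresmann's theorem, the diffeomorphism type of $(M_t,N_t)$ is locally constant there. Every stratum adjacent to $0$ contains a punctured arc, so (b) holds for all small $t$.

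Lemma~\ref{collar} now trivialises $(M,N)$. It also trivialises $\Sigma^*$, whose fibres are finitely covered by the punctured discs forming $N_t$. These trivialisations extend over $\hat T$ and over $T\times\{O\}$ by fibrewise one-point compactification of the components. Theorem~\ref{BP} concludes the proof.
\end{proof}

We also need to describe a $\chi$-constant family over a disc when $\Sigma_0$ is a curve. By Proposition~\ref{structure}, the components of $\hat\Sigma_t$ are topological discs, and those in a non-plain $V_t$ meet exactly at $\sigma_V(t)$. As in the proof of Theorem~B, the curve $\Sigma_t$ is connected. Since $\chi(\Sigma_t)=1$, it is contractible, that is, a tree of topological discs.

By Lemma~\ref{transv} along $\partial B$, the discs of $\hat\Sigma_t$ and of $\Sigma_t$ correspond bijectively to those for $t=0$. The map $n$ induces branched coverings between them, of degrees independent of $t$. If one of these coverings has a fibre consisting of one point, then by Riemann--Hurwitz it is unramified elsewhere.

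\subsection{Proof of Theorem A}
The equivalence of (i) and (ii) follows from Theorems~\ref{BP} and~\ref{Le}. The implications (i)$\Rightarrow$(iii)$\Rightarrow$(iv) are clear. Assume (iv). By Proposition~\ref{arcs} it is enough to prove (a) and (b) over a disc. If $\Sigma_0$ is a point, they follow from Lemma~\ref{noisol} and Proposition~\ref{structure}. So let $\Sigma_0$ be a curve.

Call a component of $\Sigma_t$ \emph{visible} if its transversal singularity is reducible. Let $\Sigma'_t$ be the union of the visible components, and $\hat\Sigma'_t$ its preimage. The set $\Sigma'_t$ is the closure of the set where the fourth local homology group of $X_t$ has rank at least $2$. The points of the normalisation correspond to the local connected components of $X_t\setminus\Sigma'_t$. So a homeomorphism $(X_t,O)\cong(X_0,O)$ preserves $\Sigma'$ and lifts to the normalisations. We compare four numbers.

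First count the branches of $\Sigma'$ at $O$. This shows that every visible disc of $\Sigma_t$ passes through $O$. As $\Sigma_t$ is a tree, no two of them meet elsewhere.

Next count the branches of $\hat\Sigma'$ over $O$. Each disc of $\hat\Sigma'_t$ has at least one point over $O$, hence exactly one. Its covering is unramified elsewhere.

Then count the points over $O$. If $\hat X$ is disconnected, each $V_t$ contains a disc of $\hat\Sigma'_t$. So in all cases each $V_t$ has a point over $O$, and hence exactly one, say $p_V$.

Finally count the points over $O$ where the normalisation or the curve $\hat\Sigma'$ is singular. This number is topological, by Mumford's theorem~\cite{Mu} and because the link of a singular plane curve is not an unknot. In $V_t$ such a singularity can occur only at $\sigma_V(t)$, and it occurs there exactly when it occurs for $t=0$. Hence $p_V=\sigma_V(t)$ whenever it occurs. Thus $\hat X_t$ and $\hat\Sigma'_t$ are smooth away from the points $p_V$.

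At any $x\neq O$, the germ $(X_t,x)$ now satisfies the hypotheses of Lemma~\ref{sheets}. This proves (a). For non-plain $V$, the point $n(\sigma_V(t))$ is special, so $\sigma_V(t)=p_V$. For plain $V$, the point $p_V$ lies on the smooth curve $\hat\Sigma_t\cap V_t$, because $f_t$ is singular at $O$. In both cases (b) follows from Proposition~\ref{structure}.\qed

\subsection{Proof of Theorem C}
Topological triviality implies that the family is $\chi$-constant. For the converse, the case where $X_0$ is smooth is clear. If $\Sigma_0$ is a point, take $x(t)=\Sigma_t$. If $O$ is an ordinary singular point, take any section of $\Sigma$ and use Lemma~\ref{transv}. In both cases Proposition~\ref{arcs} applies. So assume that $\Sigma_0$ is a curve and that $O$ is special.

We claim that $n(p)$ is ordinary if $p\in\hat\Sigma_t$ is neither some $\sigma_V(t)$ nor a ramification point of a covering of discs. Indeed $n$ is injective near $p$, and is an immersion outside $p$ by the Morse hypothesis. The image sheet is therefore normal, hence smooth, say $z_1=0$. Write $f_t=z_1h$. On this sheet $h$ vanishes simply along a smooth curve, so $X_t$ has normal crossings at $n(p)$.

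Over each disc of $\Sigma_t$ there lie either two discs of degree one, or one disc of degree two. In the first case, each of the two contains at most one point $\sigma_V(t)$. In the second, every point but the branch point has a preimage as in the claim. So each disc of $\Sigma_t$ has at most one special point. Intersections of discs are special and $\Sigma_t$ is connected, so $X_t$ has at most one special point.

It has at least one. Otherwise every $V$ would be plain and every covering would have degree one, and the argument of the claim would make $O$ ordinary in $X_0$. The special point $x(t)$ is thus a holomorphic section, and it lies on all the discs. By the claim it has a single preimage in each $V_t$, which is $\sigma_V(t)$ if $V$ is not plain. After translating by $x(t)$, properties (a) and (b) hold, and Proposition~\ref{arcs} applies.\qed

\section{Examples}\label{ex}

\begin{example}
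Let $f_t=zy^3-x^3-tx^2y$. Its normalisation is $(u,y)\mapsto(uy,y,u^3+tu^2)$, and $\hat\Sigma=\{y=0\}$. So it is $\chi$-constant by Theorem~B. The generic transversal singularity is an ordinary triple point. The surface $X_t$ has fewer than three local components at the points $z=0$ and $z=4t^3/27$ of the $z$-axis, and these points collide at $t=0$. Hence the family is not abstractly trivial along any section. The second half of (iv) cannot be omitted, and neither can the Morse hypothesis of Theorem~C.
\end{example}

\begin{example}
The surface germs $x^2=y^5+ty^3$ in $\CC^3$ are all singular and homeomorphic to $(\CC^2,0)$, but their embedded type changes. So the first half of (iv) cannot be omitted. The family $(x+t^3)^2=(y+t^2)^3$ is abstractly trivial and shows that $f_t$ must be assumed singular at $O$.
\end{example}

\begin{example}
Let $g=z_1^2+z_2^3+(z_3^5+z_4^7)^{11}$. By the Thom--Sebastiani theorem, the reduced homology of the Milnor fibre at any singular point is free, and every monodromy eigenvalue on it has order divisible by $6$. So the monodromy minus the identity is invertible over $\ZZ$, and all links of $\{g=0\}$ are homology spheres. They are simply connected~\cite[Theorem 5.2]{Mi}. By Edwards' theorem~\cite{Ed}, $\{g=0\}$ is a topological manifold.

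Hence $f_t(z)=g(z_1,z_2,z_3+t^7,z_4-t^5)$ is abstractly topologically equisingular, and every $f_t$ is singular at $O$. The third homology group of its Milnor fibre is nonzero only for $t=0$. Thus (iii) does not imply (i) in $\CC^4$, nor, after adding variables, in any higher dimension.
\end{example}

\end{document}
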